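\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem*{condition}{Condition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The $\omega^4$ Law for Soft Modes of the Random-Field XY Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

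\begin{document}
\maketitle

\begin{abstract}
The density of harmonic frequencies in the ground state of a disordered system is predicted to vanish like $\omega^4$ at low frequency. We prove this exponent for the random-field XY model on $\Z^d$. The number of frequencies below $\omega$, per site, lies between $c\omega^5$ and $C\omega^5\log^C(1/\omega)$. This holds at every field strength when $d=1$ and for strong fields when $d\ge2$, with ferromagnetic or $\pm1$ spin-glass couplings. One step of the proof shares an idea with the contractive drift method for Markov chains. The response of a spin to its surroundings is unbounded, but it contracts on average. This reduces the spectral question to the tail of one local Lipschitz constant, and we show that the tail exponent is $5/2$.
\end{abstract}

\section{Introduction}

Small oscillations about an energy minimum govern much of the low-temperature behavior of glasses, disordered magnets and pinned charge density waves. Their squared frequencies are the eigenvalues of the Hessian of the energy. Apart from modes forced by a symmetry, the density of frequencies is predicted to vanish like $\omega^4$. The number of modes below $\omega$ should then be of order $\omega^5$ per unit volume.

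This \emph{$\omega^4$ law} originates in the soft-potential model of glasses (Il'in, Karpov and Parshin (1987); Buchenau et al.\ (1991)). It was obtained for pinned one-dimensional media by Aleiner and Ruzin (1994) and Fogler (2002). Gurarie and Chalker (2003) proposed it as a general property of disordered ground states, with the random-field XY chain as a test case. It has since been seen in simulations of spin glasses in a random field (Baity-Jesi et al.\ (2015)) and of structural glasses (Lerner, D\"uring and Bouchbinder (2016)).

The usual explanation considers a single coordinate with energy $gt^2+bt^3+t^4$. Sampling the potential at a minimum weights it by the curvature $g$, and the minimum at $t=0$ is global only if $b^2\le4g$. If $g$ and $b$ are otherwise smoothly distributed, then $g\le\omega^2$ has probability of order $\omega^5$. In an interacting system, both the reduction to one coordinate and the smoothness need proof. The Hessian is evaluated at the solution of a nonconvex optimization problem, so each entry depends on all of the disorder. We know of no earlier proof of the exponent for an interacting system on $\Z^d$, even for $d=1$.

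\subsection{Main contributions}

This paper determines the exponent for the random-field XY model. Our decay argument shares an idea with the \emph{contractive drift} (CD) method of Qu, Blanchet and Glynn (2023) for iterated random maps. That method weights the transition kernel by the local Lipschitz constant of the map and asks for contraction only after averaging. This suits ground states, because a soft mode is a place where a local Lipschitz constant is very large. The contributions are as follows.

\begin{enumerate}[label=\roman*)]
\item We prove the $\omega^4$ law in integrated form, with a logarithmic loss in the upper bound (Theorem \ref{t:main} and Corollary \ref{c:ids}). It holds for the chain at every field strength and in every dimension for strong fields.
\item We set up a spatial contraction argument for ground states. It gives exponential decay of the linear response and of the worst-case influence of the boundary (Theorem \ref{t:decay}). The local Lipschitz constants are dependent, and a monotonicity property of the ground-state law takes the place of independence (Section \ref{s:cd}).
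\item We prove the two estimates that the heuristic takes for granted (Section \ref{s:soft}). The cubic coefficient along a soft direction is rarely small. Conversely, a soft direction can be created without losing global minimality, uniformly in the volume.
\end{enumerate}

\subsection{Related works}

The closest works are Aleiner and Ruzin (1994), Fogler (2002) and Gurarie and Chalker (2003). The exponent and the mechanism described above come from them and from the soft-potential literature, where they are supported by physical arguments and numerics. Bouchbinder et al.\ (2021) study a mean-field model by the replica method. Rigorous work on continuous spins in a random field, such as Aizenman and Wehr (1990) and Dario, Harel and Peled (2024), concerns the absence of long-range order.

For $d=1$, Theorem \ref{t:decay} is akin to the hyperbolicity of minimizers of random Lagrangian systems (E, Khanin, Mazel and Sinai (2000); Khanin and Zhang (2017); Iturriaga, Khanin and Zhang (2017)). Khanin and Zhang bound a negative moment of the quadratic growth constant at a minimizer. Proposition \ref{p:avg} is a many-factor estimate of that kind.

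Several tools come from the theory of random operators. Fractional moments and the expansion in self-avoiding paths follow Aizenman and Molchanov (1993). Averaging over diagonal entries goes back to Wegner (1981), and rare high barriers were used by Simon and Spencer (1989). Replacing the potential by the values of a solution as integration variables is the device of Kunz and Souillard (1980). Lemma \ref{l:density} is a formula of Kac--Rice type. The recursion that pins one spin at a time is a continuous version of the cavity arguments of Weitz (2006) and Gamarnik, Goldberg and Weber (2014).

Section \ref{s:prelim} defines the model and Section \ref{s:main} states the results. Section \ref{s:cd} develops the contraction argument, and Section \ref{s:soft} gives the local estimates for soft modes. Section \ref{s:proofs} contains the proofs.

\section{Preliminaries}\label{s:prelim}

On $\Z^d$, write $|x-y|$ for graph distance, $x\sim y$ for adjacency and $B_r(z)$ for the closed ball. A spin is a unit vector $\sigma_x=(\cos\theta_x,\sin\theta_x)$, and $\sigma_x^\perp=(-\sin\theta_x,\cos\theta_x)$. Fix arbitrary couplings $J_{xy}=J_{yx}\in\{-1,1\}$ on the edges. The fields $h_x\in\R^2$ are independent centered Gaussian vectors with covariance $\lambda^2I$ and density $\varphi$.

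A \emph{system} is a finite set $\Lambda\subset\Z^d$ with deterministic spins $\tau$ on its complement. Its energy is
\[
H(\sigma)=-\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{xy}\,\sigma_x\cdot\sigma_y-\sum_{x\in\Lambda}h_x\cdot\sigma_x,
\]
where sums over $\{x,y\}$ run over edges. Let $\Lambda^\circ$ be the set of sites of $\Lambda$ whose neighbors all lie in $\Lambda$. Positive constants $c,C$ may change from line to line and depend only on $d$ and $\lambda$.

\begin{assumption}\label{a:main}
Either $d=1$ and $\lambda>0$, or $\lambda\ge\lambda_0(d)$, where $\lambda_0(d)$ is the constant specified in Section \ref{s:cd}.
\end{assumption}

The minimum of $H$ is concave in $h$, and each minimizer $\sigma$ gives a supergradient $-\sigma$. So the minimizer is almost surely unique. From now on $\sigma$ denotes this \emph{ground state}. Each of its spins points along its local field, so there are $m_x\ge0$ with
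\begin{equation}\label{e:field}
h_x=m_x\sigma_x-\sum_{y\sim x}J_{xy}\sigma_y,\qquad x\in\Lambda.
\end{equation}
In particular $\big|m_x-|h_x|\big|\le2d$. Rotating the spins by $\phi\in\R^\Lambda$ displaces them by
$\delta_x=\sigma_x^\perp\sin\phi_x-\sigma_x(1-\cos\phi_x)$.
Since $\sigma_x\cdot\delta_x=-|\delta_x|^2/2$, the energy changes by exactly
\begin{equation}\label{e:energy}
\cE(\phi)=\frac12\sum_{x\in\Lambda}m_x|\delta_x|^2-\sum_{\{x,y\}\subset\Lambda}J_{xy}\,\delta_x\cdot\delta_y .
\end{equation}
Taylor's formula gives
\begin{equation}\label{e:taylor}
\cE(\phi)=\tfrac12\langle\phi,\cH\phi\rangle+\tfrac12b(\phi)+O\Big(\sum_x(1+m_x)\phi_x^4\Big).
\end{equation}
Here the Hessian $\cH$ has entries $\cH_{xx}=m_x$ and $\cH_{xy}=-J_{xy}\cos(\theta_x-\theta_y)$ for $x\sim y$, and
\[
b(\phi)=\sum_{\{x,y\}\subset\Lambda}J_{xy}\sin(\theta_x-\theta_y)\,\phi_x\phi_y(\phi_x-\phi_y).
\]
Because $|\delta_x|\le|\phi_x|$, the remainder in \eqref{e:taylor} is bounded above by $C\sum_x\phi_x^4$. The inequality $\cE(tu)\ge0$ for all real $t$ therefore implies
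\begin{equation}\label{e:cubic}
b(u)^2\le C\,\langle u,\cH u\rangle\sum_xu_x^4,\qquad u\in\R^\Lambda .
\end{equation}

By Lemma \ref{l:density} below, $\cH$ is almost surely positive definite. Write $G=\cH^{-1}$. The entry $G(x,y)$ is the derivative of $\theta_x$ with respect to $h_y$ in the direction $\sigma_y^\perp$. Thus $G(x,x)$ is the local Lipschitz constant of the map $h_x\mapsto\sigma_x$. Finally, let $\cN_\Lambda(\omega)$ be the number of eigenvalues of $\cH$ in $[0,\omega^2]$.

\begin{remark}
If $\Lambda$ is a single site, then $\E\cN_\Lambda(\omega)=\P(m_x\le\omega^2)$ is of order $\omega^4$. The exponent $5$ is therefore produced by the interaction, however strong the field is.
\end{remark}

\section{Main results}\label{s:main}

Each theorem is followed by a sketch. The complete proofs are in Section \ref{s:proofmain}.

\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, for every system and every $0<\omega\le1/3$,
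\[
c\,|\Lambda^\circ|\,\omega^5\le\E\cN_\Lambda(\omega)\le C\big(|\Lambda|\,\omega^5+|\Lambda\setminus\Lambda^\circ|\,\omega^4\big)\log^C(1/\omega).
\]
\end{theorem}

\begin{proof}[Proof sketch of Theorem \ref{t:main}]
The argument has three steps.
\begin{enumerate}[label=\roman*)]
\item Contraction on average makes $G$ decay exponentially. Up to logarithms, small eigenvalues are then counted by sites where $G(x,x)$ exceeds $\omega^{-2}$.
\item Such a site has probability $O(\omega^4)$ by a Jacobian computation. By \eqref{e:cubic}, the cubic coefficient along the soft direction is also at most of order $\omega$. We show that this costs one more factor of $\omega$.
\item For the lower bound, we put strong fields on the neighbors of $x$ and tune the field at $x$. Contraction on average shows that the rest of the system responds smoothly with probability at least $1/2$.\qedhere
\end{enumerate}
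\end{proof}

We next state the decay used in steps i) and iii). For $z\in\Lambda$, consider all configurations $\sigma'$ on $\Z^d$ that equal $\tau$ on $B_r(z)\setminus\Lambda$ and minimize the energy in $\Lambda\cap B_r(z)$ given their values elsewhere. Their values outside $B_r(z)$ are arbitrary and may depend on the fields. Let $\Delta_r(z)$ be the Euclidean diameter of the resulting set of spins $\sigma'_z$.

\begin{theorem}\label{t:decay}
Under Assumption \ref{a:main}, there is $\mu=\mu(d,\lambda)>0$ such that, for every system, all $z,y\in\Lambda$ and all integers $r\ge0$,
\[
\E\Delta_r(z)\le Ce^{-\mu r},\qquad \E|G(z,y)|^{1/8}\le Ce^{-\mu|z-y|}.
\]
\end{theorem}

\begin{proof}[Proof sketch of Theorem \ref{t:decay}]
Influence passes through a composition of random maps. For strong fields, each single-site map contracts on average. For $d=1$ the same is true of the map that crosses one unusually strong field and the whole stretch up to the next one.
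\end{proof}

An infinite-volume ground state is a configuration whose energy cannot be lowered by changing finitely many spins.

\begin{corollary}\label{c:ids}
Let Assumption \ref{a:main} hold. Let the couplings be all equal to $1$, or i.i.d.\ signs independent of the fields. Then the infinite-volume ground state is almost surely unique. If $\cH_\infty$ is its Hessian and $\cN(\omega)=\E\big[\one_{[0,\omega^2]}(\cH_\infty)(0,0)\big]$, then
\[
c\,\omega^5\le\cN(\omega)\le C\omega^5\log^C(1/\omega),\qquad 0<\omega\le1/4.
\]
In particular, $\log\cN(\omega)/\log\omega\to5$ as $\omega\downarrow0$.
\end{corollary}

These results identify the exponent. They do not remove the logarithm or give pointwise asymptotics for the density. Weak fields in $d\ge2$ are not covered.

\section{Contraction on average}\label{s:cd}

For a chain driven by a random map $f$ with local Lipschitz constant $Df$, the geometric CD condition of Qu, Blanchet and Glynn (2023) is $KV\le rV$ with $r<1$, where $KV=\E[Df\cdot V\circ f]$. The chain rule propagates this inequality, and integration along curves turns it into a bound on distances. In our setting, distance from the boundary plays the role of time. Two new difficulties appear: the Lipschitz constants are dependent, and the maps can jump.

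To deal with the first, define for $\emptyset\ne I\subset S\subset\Lambda$ the \emph{stiffness}
\[
q(S,I)=\inf\Big\{\frac{2\cE(\phi)}{\sum_{x\in I}|\delta_x|^2}:\ \phi=0\text{ off }S,\ \sum_{x\in I}|\delta_x|^2>0\Big\}.
\]
Letting $\phi\to0$ along a line gives
\begin{equation}\label{e:stifflin}
\langle v,\cH v\rangle\ge q(S,I)\sum_{x\in I}v_x^2\qquad\text{for $v$ supported in }S.
\end{equation}
Let $G_S$ be the inverse of the principal submatrix $\cH_S$. Then $G_S(x,x)\le1/q(S,\{x\})$, so inverse stiffness bounds the local Lipschitz constant. The next proposition shows that such bounds multiply as though they were independent.

\begin{proposition}\label{p:avg}
Let $I_i\subset S_i\subset\Lambda$, $1\le i\le k$, be deterministic sets with $1\le|I_i|\le4$ and $I_i\cap S_j=\emptyset$ for $i<j$. Then, for an absolute constant $C_*$ and every $\lambda>0$,
\[
\E\Big[\prod_{i=1}^kq(S_i,I_i)^{-1/4}\ \Big|\ h_x,\ x\notin I_1\cup\dots\cup I_k\Big]\le(C_*\lambda^{-1/4})^k .
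\]
\end{proposition}

To deal with jumps, we integrate the force on a spin along the circle and average over the field at that spin. We may use the same constant $C_*$.

\begin{proposition}\label{p:site}
Let $\mathcal W$ be a family of Lipschitz functions on the unit circle. Let $F$ be integrable, with $|W'-\widetilde W'|\le F$ almost everywhere for all $W,\widetilde W\in\mathcal W$. Let $\Delta(h)$ be the diameter of the set of unit vectors $\xi$ that minimize $W(\xi)-h\cdot\xi$ for some $W\in\mathcal W$. If $h$ has density $\varphi$, then $\Delta(h)$ has a measurable majorant with expectation at most $C_*\lambda^{-1}\int_0^{2\pi}F$.
\end{proposition}

Both propositions give an average cost per site of at most $\varrho=\max(C_*\lambda^{-1/4},2\pi C_*\lambda^{-1})$. The corresponding contractive kernel on $\Z^d$ is $KV(z)=\varrho\sum_{y\sim z}V(y)$.

\begin{condition}
The spatial CD condition for $V:\Z^d\to(0,\infty)$ is $KV\le V/2$.
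\end{condition}

It holds for $V\equiv1$ and for $V=e^{-|\cdot-y|}$ whenever $4ed\varrho\le1$. We let $\lambda_0(d)$ be the least $\lambda$ satisfying this inequality. For weaker fields in $d=1$, single sites are replaced by intervals. This works because the constant in Proposition \ref{p:avg} does not depend on the sizes of the sets $S_i$.

\section{Application to soft modes}\label{s:soft}

Fix $x\in\Lambda$ and put
\[
g=1/G(x,x),\qquad u=G(\cdot,x)/G(x,x).
\]
Then $u_x=1$ and $\langle u,\cH u\rangle=g$. Up to normalization, $g$ and $b(u)$ are the coefficients in the one-coordinate heuristic.

\begin{proposition}\label{p:upper}
For all $\lambda,\varepsilon>0$, we have $\P(g\le\varepsilon)\le C\varepsilon^2$. If $x\in\Lambda^\circ$ and $0<\eta\le1/3$, then
\[
\P\Big(g\le\varepsilon,\ |b(u)|\le\eta,\ \max_{y\sim x}|u_y|\le2^d\Big)\le C\varepsilon^2\eta\log^C(1/\eta).
\]
\end{proposition}

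The model has no independent random parameter that shifts $b(u)$. We use instead the direction of $\sigma_x$ and the amplitude of the mode at $x$ relative to its neighbors. The rest of the system then enters through one unknown coefficient, and our estimate is uniform in that coefficient.

\begin{proposition}\label{p:lower}
Under Assumption \ref{a:main}, for $x\in\Lambda^\circ$ and $0<\varepsilon\le1$,
\[
\P\big(g\le\varepsilon,\ \|u\|_2\le C\big)\ge c\,\varepsilon^{5/2}.
\]
\end{proposition}

Strongly pinned neighbors give the spin at $x$ a weak easy axis. A field of the right size along the hard axis then creates a quartic minimum, as in the single-particle model of Stoner and Wohlfarth (1948). The proof shows that this survives coupling to the whole lattice.

\section{Proofs}\label{s:proofs}

Propositions \ref{p:avg}--\ref{p:upper} are proved directly. Theorem \ref{t:decay} uses Propositions \ref{p:avg} and \ref{p:site}. Proposition \ref{p:lower} uses Theorem \ref{t:decay}, and Theorem \ref{t:main} uses all of these.

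\subsection{Proofs for Section \ref{s:main}}\label{s:proofmain}

\begin{lemma}\label{l:local}
Let $\emptyset\ne I\subset S\subset\Lambda$. Define $a$ on $\Z^d$ in either of two ways:
\begin{enumerate}[label=\roman*)]
\item $a_x=|\sigma'_x-\sigma_x|$, where $\sigma'$ minimizes the energy in $S$ given its values off $S$;
\item $a_x=|v_x|$, where $v$ vanishes off $\Lambda$ and $\cH v=0$ on $S$.
\end{enumerate}
Then
\[
q(S,I)\sum_{x\in I}a_x^2\le2\sum_{x\in S,\ y\notin S,\ y\sim x}a_xa_y .
\]
\end{lemma}

\begin{proof}
In case i), let $\delta=\sigma'-\sigma$ correspond to rotations $\phi$. Replacing $\sigma'$ by $\sigma$ on $S$ cannot lower the energy. By \eqref{e:field}, this says that $\cE(\phi\one_S)\le\sum_{x\in S,\,y\notin S,\,y\sim x}J_{xy}\delta_x\cdot\delta_y$. In case ii), combine $\langle v\one_S,\cH v\rangle=0$ with \eqref{e:stifflin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:decay}]
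\emph{Strong fields.} Let $\lambda\ge\lambda_0$. For $z\ne y$, block inversion gives
\[
G_\Lambda(z,y)=-G_\Lambda(z,z)\sum_{z'\in\Lambda,\ z'\sim z}\cH_{zz'}G_{\Lambda\setminus\{z\}}(z',y).
\]
Iterating, we obtain
\[
|G(z,y)|\le\sum_\gamma\prod_{i=0}^kq\big(\Lambda\setminus\{\gamma_0,\dots,\gamma_{i-1}\},\{\gamma_i\}\big)^{-1},
\]
where $\gamma=(\gamma_0,\dots,\gamma_k)$ runs over self-avoiding paths in $\Lambda$ from $z$ to $y$. With $V=e^{-|\cdot-y|}$, Proposition \ref{p:avg} and the CD condition give
\[
\E|G(z,y)|^{1/4}\le\varrho\sum_{k\ge0}K^k\one_{\{y\}}(z)\le\varrho\sum_{k\ge0}K^kV(z)\le2\varrho\, e^{-|z-y|}.
\]

Now let $r\ge1$. For each choice of spins outside $B_r(z)$, let $W(s)$ be the minimal energy in $\Lambda\cap B_r(z)$ when the angle at $z$ is $s$, with the term containing $h_z$ omitted. This function is Lipschitz. At a point of differentiability,
\[
W'(s)=-(-\sin s,\cos s)\cdot\sum_{y\sim z}J_{zy}\sigma'_y
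\]
for any constrained minimizer $\sigma'$. Hence Proposition \ref{p:site} applies with
\[
F(s)=\sum_{y\in\Lambda,\ y\sim z}\Delta^s_{r-1}(y),
\]
where $\Delta^s$ refers to the system $\Lambda\setminus\{z\}$ with the angle at $z$ pinned to $s$. These diameters are upper semicontinuous in $(s,h)$, hence measurable. Neither $F$ nor the functions $W$ depend on $h_z$. If $\mathcal F(r)$ is the supremum of $\E\Delta_r(z)$ over all systems and sites, it follows that
\[
\mathcal F(r)\le2d\varrho\,\mathcal F(r-1)\le\mathcal F(r-1)/2.
\]
Since $\mathcal F(0)\le2$, both bounds are proved in this case.

\emph{The chain.} Let $d=1$, and let $M\ge1$ be a constant to be chosen. Call $j\in\{3,6,9,\dots\}$ a \emph{barrier} if $j\le r$ and both $|h_{z-j}|$ and $|h_{z+j}|$ are at least $M+2$. List the barriers as $j_1>\dots>j_k$ and set $j_{k+1}=-1$. Put
\[
S_i=\Lambda\cap B_{j_i}(z),\qquad I_i=\Lambda\cap\{z\pm(j_i-1),\,z\pm(j_{i+1}+1)\},\qquad q_i=q(S_i,I_i).
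\]
If $I_i$ is empty, set $q_i=\infty$ and take maxima over $I_i$ to be zero. The nonempty sets satisfy the hypotheses of Proposition \ref{p:avg}. Moreover, no $I_i$ contains a site whose field is used to define barriers.

Let $a$ be as in Lemma \ref{l:local} for $S=\Lambda\cap B_r(z)$, with $a=0$ on $B_r(z)\setminus\Lambda$. The lemma then also applies to subsets of $S$. Write $X=\max_{I_i}a$ and $Y=\max_\pm a_{z\pm(j_i+1)}$. Since $q(\{x\},\{x\})=m_x$, the lemma for single sites gives $a_{z\pm j_i}\le2(X+Y)/M$. The lemma for $(S_i,I_i)$ then gives $q_iX^2\le8(X+Y)Y/M$. Therefore
\[
X\le D_iY,\qquad D_i=11M^{-1/2}(1+1/q_i).
\]
Composing these inequalities yields
\begin{equation}\label{e:chain}
a_z\le D\max_{B_{r+1}(z)}a,\qquad D=\prod_{i=1}^kD_i .
\end{equation}

Condition on the barriers, expand $\prod_i(1+q_i^{-1/4})$, and apply Proposition \ref{p:avg} to each term. The conditional expectation of $D^{1/4}$ is at most
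\[
\big[(11M^{-1/2})^{1/4}(1+C_*\lambda^{-1/4})\big]^k\le2^{-k}
\]
once $M=M(\lambda)$ is large. The number $k$ is binomial, with $\lfloor r/3\rfloor$ trials and a positive success probability. Thus $\E D^{1/4}\le Ce^{-cr}$.

By \eqref{e:chain}, $\Delta_r(z)\le4\min(1,D)$, which gives the first bound. For the second, take $a=|G(\cdot,y)|$ and $r=|z-y|-1$. Positive definiteness gives
\[
|G(z,y)|\le D\max_{x\in\Lambda\cap B_{r+1}(z)}G(x,x).
\]
Proposition \ref{p:avg} gives $\E G(x,x)^{1/4}\le C$, which also covers $z=y$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Lower bound.} Let $\Pi=\one_{[0,\omega^2]}(\cH)$ and $x\in\Lambda^\circ$. On the event of Proposition \ref{p:lower} with $\varepsilon=\omega^2/4$,
\[
\|u-\Pi u\|_2^2\le\omega^{-2}\langle u,\cH u\rangle\le1/4.
\]
Hence $(\Pi u)_x\ge1/2$, and so $\Pi(x,x)\ge1/(4\|u\|_2^2)\ge c$. Take expectations and sum over $x\in\Lambda^\circ$.

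\emph{Upper bound.} We may assume that $\omega$ is small. By Theorem \ref{t:decay} and Markov's inequality, there is $C_1$ such that, with $\ell(t)=C_1\log t$,
\begin{equation}\label{e:tail}
\P\Big(\sum_{|y-x|>\ell(t)}|G(x,y)|>1\Big)\le t^{-3},\qquad t\ge3 .
\end{equation}

Call $x$ a \emph{peak} if $G(y,y)\le(1+|x-y|)^dG(x,x)$ for all $y\in\Lambda$. At a peak, $|u_y|\le(1+|x-y|)^{d/2}$. Suppose also that $G(x,x)\ge t$ and that the event in \eqref{e:tail} fails. Then $\sum_yu_y^4\le C\ell(t)^{3d}$, and \eqref{e:cubic} gives $|b(u)|\le Ct^{-1/2}\ell(t)^{3d/2}$. By Proposition \ref{p:upper}, for large $t$,
\[
\P\big(x\text{ is a peak},\ G(x,x)\ge t\big)\le
\begin{cases}Ct^{-5/2}\log^Ct,&x\in\Lambda^\circ,\\ Ct^{-2},&x\in\Lambda\setminus\Lambda^\circ.\end{cases}
\]
For any $x$, let $y$ maximize $G(y,y)(1+|x-y|)^{-d}$. The triangle inequality shows that $y$ is a peak, and $G(y,y)\ge(1+|x-y|)^dG(x,x)$. Summing over $x$ and $y$ gives
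\begin{equation}\label{e:count}
\sum_{x\in\Lambda}\P\big(G(x,x)\ge t\big)\le C|\Lambda|\,t^{-5/2}\log^Ct+C|\Lambda\setminus\Lambda^\circ|\,t^{-2}.
\end{equation}

Set $\ell=\ell(\omega^{-2})$. Delete row and column $x$ of $G$ whenever
\[
G(x,x)\ge\frac1{2\omega^2(2\ell+1)^d}\qquad\text{or}\qquad\sum_{|y-x|>\ell}|G(x,y)|>1 .
\]
Since $G(x,y)^2\le G(x,x)G(y,y)$, the remaining matrix has absolute row sums at most $1+\omega^{-2}/2<\omega^{-2}$. By interlacing, $\cN_\Lambda(\omega)$ is at most the number of deleted sites. Now apply \eqref{e:tail} and \eqref{e:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ids}]
All bounds are uniform in the couplings and may be averaged over them. An infinite-volume ground state exists by compactness. Any two differ at $z$ by at most $\Delta_r(z)$, computed with $\Lambda=B_r(z)$. Theorem \ref{t:decay} therefore gives uniqueness.

Let $\Lambda$ run through growing cubes. Away from the boundary, $\cH^k(x,x)$ is a fixed polynomial in the couplings, fields and spins in $B_{k+1}(x)$. Its expectation is bounded uniformly in $x$ and $\Lambda$. By Theorem \ref{t:decay}, it follows that $|\Lambda|^{-1}\E\operatorname{tr}\cH^k\to\E\cH_\infty^k(0,0)$. These limits are at most $(C\sqrt k)^k$, so they determine the limiting measure. Thus $|\Lambda|^{-1}\E\cN_\Lambda(\omega)\to\cN(\omega)$ at continuity points. Theorem \ref{t:main} and right continuity give the result.
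\end{proof}

\subsection{Proofs for Section \ref{s:cd}}

We now regard $h$, $\cE$, $\cH$ and $q$ as functions of arbitrary $(\theta,m)\in(\R/2\pi\Z)^\Lambda\times\R^\Lambda$, through \eqref{e:field} and \eqref{e:energy}. Let $\cG$ be the set of $(\theta,m)$ for which $\cE\ge0$ everywhere.

\begin{lemma}\label{l:density}
The ground-state pair $(\theta,m)$ has density
\[
f_\Lambda(\theta,m)=\one_\cG\,\det\cH\,\prod_{x\in\Lambda}\varphi(h_x).
\]
The factor $\one_\cG\det\cH$ is nondecreasing in each $m_x$.
\end{lemma}

\begin{proof}
Differentiating \eqref{e:field} gives $\sigma_x^\perp\cdot dh_x=(\cH\,d\theta)_x$, while $\sigma_x\cdot dh_x$ equals $dm_x$ plus terms in $d\theta$. So the map $(\theta,m)\mapsto h$ has Jacobian $|\det\cH|$. The preimages of $h$ in $\cG$ correspond to its ground states, so almost every $h$ has exactly one. The area formula gives the density. Increasing $m_x$ increases both $\cE$ and the matrix $\cH$, which is positive semidefinite on $\cG$. This gives the monotonicity.
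\end{proof}

\begin{proof}[Proof of Proposition \ref{p:avg}]
Write $q_i=q(S_i,I_i)$. It depends only on $\theta$ and $(m_x)_{x\in S_i}$, and it is nonnegative on $\cG$. Interpret $q_i^{-1/2}$ as $0$ when $q_i<0$. Put $w_i=\prod_{x\in I_i}e^{-|h_x|/\lambda-1/2}$.

Consider the shift $m\mapsto m+t\one_{I_1}$ with $0\le t\le\lambda$. It adds $t$ to $q_1$, adds $t\sigma_x$ to $h_x$ for $x\in I_1$, and leaves the other fields unchanged. Lemma \ref{l:density} gives
\[
w_1f_\Lambda(\theta,m)\le f_\Lambda(\theta,m+t\one_{I_1}).
\]
Let $Y_0\ge0$ be a function of the fields outside $\bigcup_iI_i$. Then $Y=Y_0\prod_{i\ge2}w_iq_i^{-1/2}$ is invariant under the shift. Averaging over $t$ and changing variables, we obtain
\[
\E\big[Yw_1q_1^{-1/2}\big]\le\E\Big[\frac Y\lambda\int_0^{\min(\lambda,q_1)}(q_1-t)^{-1/2}\,dt\Big]\le2\lambda^{-1/2}\,\E Y .
\]
Repeat this for $I_2,\dots,I_k$. It follows that the conditional expectation of $\prod_iw_iq_i^{-1/2}$ is at most $(2\lambda^{-1/2})^k$. By independence of the fields, that of $\prod_iw_i^{-1}$ is at most the $k$th power of an absolute constant. The conditional Cauchy--Schwarz inequality gives the claim.
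\end{proof}

\begin{proof}[Proof of Proposition \ref{p:site}]
Fix $W_0\in\mathcal W$ and let $\eta=\int F$. We may assume $\eta>0$, since otherwise all members of $\mathcal W$ have the same, almost surely unique, minimizer. Let $\xi,\xi'$ be two of the minimizers defining $\Delta(h)$.

\emph{Distant pairs.} Suppose $|\xi-\xi'|\ge1/2$. Then $\xi$ and $\xi'$ differ by at least $1/3$ in some coordinate $j$. Since $W-W_0$ has oscillation at most $\eta$, both attain
$\Phi(h)=\max_{|\zeta|=1}(h\cdot\zeta-W_0(\zeta))$
to within $\eta$. With $t=9\eta$, it follows that
\[
\Phi(h+te_j)+\Phi(h-te_j)-2\Phi(h)\ge t/3-2\eta=\eta .
\]
As $\Phi$ is convex and $1$-Lipschitz, this second difference is nonnegative and its integral over $h^j$ is at most $2t^2$. The density of $h^j$ is at most $1/\lambda$. So distant pairs occur only on an event of probability at most $324\eta/\lambda$.

\emph{Close pairs.} Suppose $|\xi-\xi'|<1/2$, and choose $j$ with $|\xi^j|\ge1/\sqrt2$. Both points lie in the same half circle $\{\pm\zeta^j\ge0\}$. Parametrize it by the other coordinate $v\in[-1,1]$. Then $|\xi-\xi'|\le3|v-v'|$.

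Fix such a half circle and fix $h^j$. Absorb the term $-h^j\zeta^j$ into all the functions $W$, and write $s$ for the other component of $h$. Let $A(v)\in[0,\eta]$ be the integral of $F$ over the arc from $-1$ to $v$. For almost every $s$, the function $W_0(v)\pm A(v)-sv$ has a unique minimizer $v_\pm(s)$. Both $W_0+A-W$ and $W-W_0+A$ are nondecreasing, so every minimizer of $W(v)-sv$ lies in $[v_+(s),v_-(s)]$. The Lipschitz function
\[
s\mapsto\min_v(W_0+A-sv)-\min_v(W_0-A-sv)
\]
takes values in $[0,2\eta]$ and has derivative $v_--v_+\ge0$. Hence $\E(v_--v_+)\le2\eta/\lambda$. Summing over the four half circles and adding the distant pairs completes the proof.
\end{proof}

\subsection{Proofs for Section \ref{s:soft}}

Let $N$ be the set of neighbors of $x$ in $\Lambda$, and let $O=\Lambda\setminus(N\cup\{x\})$. No two sites of $N$ are adjacent. By reversing spins, fields and incident couplings at sites of $N$, we may assume $J_{xy}=1$ for $y\in N$. This preserves $\cH$, $b$ and the law of the fields. Define
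\[
R=-\cH_O^{-1}\cH_{ON},\quad \Sigma=\cH_{NO}\cH_O^{-1}\cH_{ON},\quad T=\diag(m_N)-\Sigma,\quad \bc=\big(\cos(\theta_x-\theta_y)\big)_{y\in N}.
\]
Block elimination gives
\[
u_N=T^{-1}\bc,\qquad u_O=Ru_N,\qquad g=m_x-\bc^\top T^{-1}\bc,
\]
and Lemma \ref{l:density} becomes
\begin{equation}\label{e:factor}
f_\Lambda=f_O\cdot\one_\cG\;g\,\det T\prod_{y\in N\cup\{x\}}\varphi(h_y).
\end{equation}
For each fixed $\theta_N$, the factor $f_O$ is a probability density in $(\theta_O,m_O)$. It is the ground-state density of the system $O$ with the angles $\theta_N$ pinned. We write vectors on $\Lambda$ in the order $(x,N,O)$ and set $b_O(a)=b(0,a,Ra)$ for $a\in\R^N$. The density $f_O$, the matrices $R$ and $\Sigma\ge0$, and the cubic form $b_O$ do not depend on $(\theta_x,m_x,m_N)$.

\begin{proof}[Proof of Proposition \ref{p:upper}]
Where $f_\Lambda>0$, we have $g>0$ and $0<T\le\diag(m_N)$. In particular $\det T\le\prod_{y\in N}m_y$. The Gaussian factor in \eqref{e:factor} is at most $Ce^{-c|m_N|^2}$. The vector $u$ does not depend on $m_x$, and
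\[
\int g\,\one_{\{0<g\le\varepsilon\}}\,dm_x=\varepsilon^2/2.
\]
This proves the first assertion.

Now let $x\in\Lambda^\circ$ and $n=|N|=2d$. Write $\lesssim$ for inequality up to a factor $C\log^C(1/\eta)$. It suffices to bound
\[
\mathcal I=\int\one\{T>0,\ |b(u)|\le\eta,\ \|u_N\|_\infty\le2^d\}\,\det T\;e^{-c|m_N|^2}\,dm_N\,d\theta_x,
\]
uniformly in $\Sigma$ and $b_O$, by a function of $\theta_N$ whose integral is $\lesssim\eta$. We use the following consequence of dyadic decomposition. If $X\ge0$ is defined on a space of total measure at most $C$, and $\meas\{X\le v\}\le Cv$ for all $v>0$, then
\begin{equation}\label{e:dyadic}
\int\min(1,a/X)\lesssim\min(1,a)\qquad\text{for all }a\ge c\eta .
\end{equation}

\emph{Step 1: small coordinates.} By Cramer's rule, $u_y\det T$ is affine in each $m_{y'}$, $y'\in N\setminus\{y\}$, and the coefficient of their product is $\bc_y$. For a bounded integrable weight $w\ge0$,
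\[
\int|\alpha m+\beta|^{-1/2}w(m)\,dm\le C_w|\alpha|^{-1/2}.
\]
Applying this one variable at a time gives
\[
\int_{T>0}|u_y|^{-1/2}\det T\;e^{-c|m_N|^2}\,dm_N\le C|\bc_y|^{-1/2}.
\]
The right side is integrable in $\theta_x$. So the region $\min_N|u_y|<\eta^2$ contributes at most $C\eta$ to $\mathcal I$, and we discard it.

\emph{Step 2: change of variables.} For fixed $\theta_x$, the equations $m_yu_y=\bc_y+(\Sigma u_N)_y$ show that $m_N\mapsto u_N$ is injective, with
\[
dm_N=\det T\,\frac{du_N}{\prod_N|u_y|}.
\]
At the cost of summing over orderings, label $N$ by $1,\dots,n$ so that $|u_1|\ge\dots\ge|u_n|$. Put $\rho=u_1$ and $t_j=u_j/\rho$, so that $t_1=1$. Then
\[
\frac{du_N}{\prod_N|u_y|}=\frac{d\rho}{|\rho|}\prod_{j\ge2}\frac{dt_j}{|t_j|},
\]
and each factor has total mass $\lesssim1$.

Let $s=|\sin(\theta_{n-1}-\theta_n)|$. Since $\bc=Tu_N$, we have $s\le|\bc_{n-1}|+|\bc_n|\le C|m_N||\rho|$. Therefore
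\begin{equation}\label{e:weight}
(\det T)^2e^{-c|m_N|^2}\le C\min(1,|\rho|/s).
\end{equation}
With $\zeta_j=e^{-i\theta_j}$, $A=\sum_jt_j\zeta_j$ and $B=\sum_jt_j^2\zeta_j$, we have
\[
b(u)=\rho\,\big\{\beta\rho^2+\im[e^{i\theta_x}(A-\rho B)]\big\},\qquad\beta=b_O(t).
\]

\emph{Step 3: integration over $\theta_x$ and $\rho$.} For $r\ge0$, $v>0$ and real $k$,
\begin{equation}\label{e:sine}
\meas\{\theta:|r\sin\theta+k|\le v\}\le C\min\Big(1,\ \sqrt{v/r},\ \frac v{\sqrt{|r^2-k^2|}}\Big).
\end{equation}
The first two bounds are elementary, and they imply the third when $\big|r-|k|\big|\le2v$. If $|k|>r+2v$, the set is empty. If $|k|<r-2v$, then $r^2\cos^2\theta\ge(r^2-k^2)/2$ on the set, which gives the third bound.

By \eqref{e:weight} and \eqref{e:sine}, integration over $\theta_x$ leaves at most
\[
C\min\Big(1,\frac\eta{s\sqrt{|P(\rho)|}}\Big),\qquad P(\rho)=|A-\rho B|^2-\beta^2\rho^4 .
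\]
Outside a null set, $AB\ne0$. Define
\[
\gamma=\frac{\re(A\bar B)}{|A||B|},\qquad\kappa=9\gamma^2-8,\qquad\chi=|A|\,|\kappa|^{1/2}.
\]
On a dyadic interval write $\rho=\rho_0v$ with $v\in[1,2]$, and let $\widetilde P(v)=v^{-4}P(\rho_0v)$. Differentiation removes $\beta$. With $\xi=\rho_0v|B|/|A|$,
\[
\widetilde P'(v)=-2v^{-5}|A|^2Q(\xi),\qquad Q(\xi)=\xi^2-3\gamma\xi+2 .
\]
We have $Q\ge1/2$ for $|\xi|\le1/2$, and $(Q')^2-4Q=\kappa$ everywhere. Hence $|Q|+|\xi Q'|\ge c|\kappa|$, and so
\[
|\widetilde P'|+|\widetilde P''|\ge c\chi^2\quad\text{on }[1,2].
\]
Since $\widetilde P$ is rational of bounded degree, $[1,2]$ splits into boundedly many intervals on each of which $|\widetilde P'|\ge c\chi^2$ or $|\widetilde P''|\ge c\chi^2$. Thus $\meas\{|\widetilde P|\le w^2\chi^2\}\le Cw$ for all $w>0$. By \eqref{e:dyadic}, the integral over $\rho$ is $\lesssim\min(1,\eta/(s\chi))$, uniformly in $\beta$. It remains to prove
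\begin{equation}\label{e:last}
\int\min\Big(1,\frac\eta{s\chi}\Big)\,d\theta_N\prod_{j\ge2}\frac{dt_j}{|t_j|}\lesssim\eta .
\end{equation}

\emph{Step 4: the zeros of $\kappa$.} If $|t_2|\le c_0$ for a small constant $c_0$, then $A$ and $B$ are both close to $\zeta_1$, so $\chi\ge1/2$. This part of \eqref{e:last} follows from \eqref{e:dyadic} with $X=s$. Assume from now on that $c_0\le|t_2|\le1$.

Let $L_\pm=\re(A\bar B)\pm\sqrt8\,\im(A\bar B)$. Then $L_+L_-=|A|^2|B|^2\kappa$ and $\max_\pm|L_\pm|\ge|A||B|$, so
\begin{equation}\label{e:L}
\min_\pm|L_\pm|\le|A||B||\kappa| .
\end{equation}
As a function of $\theta_1$, each $L_\pm$ is a constant plus a sinusoid of amplitude
\[
r_\pm=\Big|\sum_{j\ge2}t_j(\alpha+\bar\alpha t_j)\zeta_j\Big|,\qquad\alpha=1\mp i\sqrt8 .
\]
The coefficient of $\zeta_2$ has modulus at least $c_0$, because $|\alpha+\bar\alpha t|^2=(1+t)^2+8(1-t)^2\ge1$ for real $t$.

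\emph{Step 5: the case $d\ge2$.} Here $s$ does not involve $\theta_1$, $\theta_2$ or $t_2$. Put $w=\big||A-\zeta_1|-1\big|$. Then $w\le|A|$, and $w$ does not involve $\theta_1$. By \eqref{e:L}, $\chi^2\ge cw\min_\pm|L_\pm|$. Using \eqref{e:sine} and \eqref{e:dyadic}, the integral over $\theta_1$ in \eqref{e:last} is
\[
\lesssim\sum_\pm\min\Big(1,\frac\eta{s\sqrt{wr_\pm}}\Big)\le\sum_\pm\Big[\min\Big(1,\frac\eta{sw}\Big)+\min\Big(1,\frac\eta{sr_\pm}\Big)\Big].
\]
In the variables $(t_2,\theta_2)$, the sets $\{r_\pm\le v\}$ have measure at most $Cv$ by Step 4. The same holds for $\{w\le v\}$, because $t_2\zeta_2$ has a bounded density in the plane. Apply \eqref{e:dyadic} in these variables and then in $\theta_n$. This proves \eqref{e:last}.

\emph{Step 6: the case $d=1$.} Put $t=t_2$, $\vartheta=\theta_1-\theta_2$ and $w=1-|t|$. Then $s=|\sin\vartheta|$, $r_\pm\ge c_0$, $\min(|A|,|B|)\ge c(w+s)$, and
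\[
A\bar B=(1+t)(1-t+t^2+t\cos\vartheta)+i\,t(1-t)\sin\vartheta .
\]
Where $|\kappa|\ge1/2$, we have $s\chi\ge csw$, and two applications of \eqref{e:dyadic} suffice.

For fixed $t$, let $\Omega_t=\{\vartheta:|\kappa|<1/2\}$. On this set, the absolute values of the real and imaginary parts of $A\bar B$ are both comparable to $|A||B|$. We claim that $s\asymp w$ on $\Omega_t$ and that
\begin{equation}\label{e:claim}
\meas\{\vartheta\in\Omega_t:|\kappa|\le v^2\}\le Cvw,\qquad0<v\le1 .
\end{equation}

If $t>0$, then $c(w+s)^2\le|A||B|\le Cws$. So $s\asymp w$ and $|A||B|\asymp w^2$, and \eqref{e:claim} follows from \eqref{e:L} and \eqref{e:sine}.

If $t<0$, the real part is comparable to $w$ and the absolute imaginary part to $s$. So $s\asymp w\asymp|A||B|$, and \eqref{e:L} gives $\min_\pm|L_\pm|\le Cv^2w$ on the set in \eqref{e:claim}. When $w$ is below a small constant, $|\partial_\vartheta L_\pm|\ge c$ on the two arcs where $s\le Cw$, which gives \eqref{e:claim}. For the remaining $w$, \eqref{e:sine} gives it.

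On $\Omega_t$ we now have $s\chi\ge cw^2|\kappa|^{1/2}$. Apply \eqref{e:dyadic} with the measure $d\vartheta/w$ and $X=|\kappa|^{1/2}$. The integral over $\Omega_t$ is
\[
\lesssim w\min(1,\eta/w^2)\le\min(1,\eta/w).
\]
Integrating over $t$ proves \eqref{e:last}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
We bound the integral of \eqref{e:factor} from below. Restrict $\theta_N$ to $|\theta_y|\le1/10$ for all $y\in N$. The two eigenvalues of $Q_0=\sum_{y\in N}\sigma_y^\perp(\sigma_y^\perp)^\top$ then differ by $|\sum_ye^{2i\theta_y}|\ge1$.

\emph{Step 1: the response of the outside.} Let $\cE_O(a,\psi)$ be $\cE(0,a,\psi)$ with the terms containing $m_N$ omitted, and let
\[
U(a)=\min_{\psi\in[-\pi,\pi]^O}\cE_O(a,\psi).
\]
The minimizers correspond to ground states of $O$ with pinned angles $\theta_N+a$. Put $r_z=|z-x|$, $q_z=q(O,\{z\})$ and $\nu=\mu/2$.

Apply Theorem \ref{t:decay} and Proposition \ref{p:avg} to the system $O$, noting that $B_{r_z-2}(z)$ avoids $N$. Markov's inequality and a union bound give an event of $f_O$-probability at least $1/2$ on which
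\begin{equation}\label{e:good}
|(Ra)_z|\le Ce^{-\nu r_z}|a|,\qquad|\psi_z|\le Ce^{-\nu r_z},\qquad1+m_z+1/q_z\le Ce^{\nu r_z/4}
\end{equation}
for all $z\in O$, all $a$ and all minimizers $\psi$. We work on this event, where $R$, $\Sigma$ and $b_O$ are bounded. We claim that
\begin{equation}\label{e:U}
U(a)\ge-\tfrac12a^\top\Sigma a+\tfrac12b_O(a)-C|a|^4,\qquad a\in[-\pi,\pi]^N .
\end{equation}

Let $\psi$ be a minimizer and put $v=\psi-Ra$. Let $\epsilon_z$ be the largest absolute coordinate of $(0,a,\psi)$ or $(0,a,Ra)$ on $B_1(z)$. On the segment from $Ra$ to $\psi$, the Hessian form of $\cE_O(a,\cdot)$ at $v$ differs from $\langle v,\cH_Ov\rangle$ by at most
\[
C\sum_{z\in O}(1+m_z)\epsilon_zv_z^2\le\Big(C\sum_{z\in O}\frac{(1+m_z)\epsilon_z}{q_z}\Big)\langle v,\cH_Ov\rangle,
\]
where we used \eqref{e:stifflin}. By \eqref{e:good}, the terms of the last sum have a deterministic summable majorant. Lemma \ref{l:local} gives $q_z\psi_z^2\le C|a|$, so each term tends to zero with $|a|$ at a deterministic rate. Hence the factor in parentheses is at most $1/2$ when $|a|\le a_0$, for some $a_0=a_0(d,\lambda)>0$. For such $a$,
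\[
U(a)\ge\cE_O(a,Ra)+\nabla_\psi\cE_O(a,Ra)\cdot v+\tfrac14\langle v,\cH_Ov\rangle .
\]

The linear part of the gradient vanishes by the definition of $R$. Its $z$th coordinate is therefore at most $C(1+m_z)e^{-2\nu r_z}|a|^2$ in absolute value. By \eqref{e:stifflin} and \eqref{e:good}, the middle term is at least $-C|a|^2\langle v,\cH_Ov\rangle^{1/2}$. So $U(a)\ge\cE_O(a,Ra)-C|a|^4$, and \eqref{e:taylor} gives \eqref{e:U} for $|a|\le a_0$. For larger $|a|$ it follows from $U\ge-C$, which holds because $\cE_O(0,\cdot)\ge0$.

\emph{Step 2: the response of the neighbors.} Restrict $m_N$ to $[M,M+1]^N$, where $M$ is large. Constants do not depend on $M$ until it is fixed in Step 3. Given $p=\delta_x$, the minimum of $\cE$ over all other spins is $\frac12m_x|p|^2+\Psi(p)$, where
\[
\Psi(p)=\min_{a\in[-\pi,\pi]^N}\Big\{U(a)+\sum_{y\in N}\big[(m_y+p\cdot\sigma_y)(1-\cos a_y)-(p\cdot\sigma_y^\perp)\sin a_y\big]\Big\}.
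\]
We have $|p|\le2$, $U(0)=0$ and $U(a)\ge-C|a|^2$. So a minimizer satisfies $|a|\le C|p|/M$. Define
\[
Lp=(p\cdot\sigma_y^\perp)_{y\in N},\qquad\mathcal T(a,p)=\tfrac12b_O(a)+\tfrac12\sum_{y\in N}(p\cdot\sigma_y)a_y^2 .
\]
On the ball $|a|\le C|p|/M$, we have $|\nabla_a\mathcal T|\le C|p|^2/M$. By \eqref{e:U}, the expression in braces is there at least
\[
\tfrac12a^\top Ta-a\cdot Lp+\mathcal T(a,p)-CM^{-3}|p|^4 .
\]
Since $T=MI+O(1)$, completing the square about $a=T^{-1}Lp$ gives
\begin{equation}\label{e:Psi}
\Psi(p)\ge-\tfrac12p^\top Qp+\Psi_3(p)-CM^{-3}|p|^4 .
\end{equation}
Here $Q=L^\top T^{-1}L=Q_0/M+O(M^{-2})$, and $\Psi_3(p)=\mathcal T(T^{-1}Lp,p)$ is a cubic form with coefficients $O(M^{-2})$. Neither depends on $(\theta_x,m_x)$.

\emph{Step 3: tuning the spin at $x$.} Write $p=s\sigma_x^\perp-k\sigma_x$, where $s=\sin\phi_x$ and $k=1-\cos\phi_x$. Then $|p|^2=2k$ and $s^2=2k-k^2$. Consequently
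\[
\Psi_3(p)=2\Psi_3(\sigma_x^\perp)sk+O(M^{-2}k^2).
\]
Since $L\sigma_x^\perp=\bc$, we have $g=m_x-\sigma_x^\perp\cdot Q\sigma_x^\perp$. Let $\Gamma\ge1/(2M)$ be the difference of the eigenvalues of $Q$. Let $\theta^*$ be a value of $\theta_x$ for which $\sigma_x^\perp$ is a top eigenvector. By \eqref{e:Psi},
\begin{equation}\label{e:final}
\cE(\phi)\ge\tfrac12gs^2+\beta(\theta_x)\,sk+\tfrac12\big(g+\Gamma\cos2(\theta_x-\theta^*)-CM^{-2}\big)k^2
\end{equation}
for all $\phi$, where
\[
\beta(\theta_x)=\tfrac12\Gamma\sin2(\theta_x-\theta^*)+2\Psi_3(\sigma_x^\perp).
\]

For large $M$, the function $\beta$ has opposite signs at $\theta^*\pm1/4$, so it has a zero $\theta^0$ between them. Also, when $|\theta_x-\theta^0|\le1/4$ and $g\ge0$, the last parenthesis in \eqref{e:final} is at least $1/(8M)$. Fix such an $M$. Since $|\beta(\theta_x)|\le C|\theta_x-\theta^0|$, the right side of \eqref{e:final} is a nonnegative quadratic form in $(s,k)$ whenever
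\[
\varepsilon/2\le g\le\varepsilon,\qquad|\theta_x-\theta^0|\le c\sqrt\varepsilon .
\]

All these values of $(\theta_x,m_x)$ therefore give points of $\cG$, and they form a set of measure at least $c\varepsilon^{3/2}$. On this set $\|u\|_2\le C$, and the factor multiplying $f_O$ in \eqref{e:factor} is at least $c\varepsilon$. Integrating over $(\theta_x,m_x)$, then over $m_N$, the event \eqref{e:good} and $\theta_N$, gives probability at least $c\varepsilon^{5/2}$.
\end{proof}

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Aizenman, M. and Molchanov, S. (1993). Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} \textbf{157} 245--278.
\item Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} \textbf{130} 489--528.
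\item Aleiner, I. L. and Ruzin, I. M. (1994). Density of states of localized phonons in a pinned Wigner crystal. \emph{Phys. Rev. Lett.} \textbf{72} 1056.
\item Baity-Jesi, M., Mart\'in-Mayor, V., Parisi, G. and Perez-Gaviro, S. (2015). Soft modes, localization, and two-level systems in spin glasses. \emph{Phys. Rev. Lett.} \textbf{115} 267205.
\item Bouchbinder, E., Lerner, E., Rainone, C., Urbani, P. and Zamponi, F. (2021). Low-frequency vibrational spectrum of mean-field disordered systems. \emph{Phys. Rev. B} \textbf{103} 174202.
\item Buchenau, U., Galperin, Yu. M., Gurevich, V. L. and Schober, H. R. (1991). Anharmonic potentials and vibrational localization in glasses. \emph{Phys. Rev. B} \textbf{43} 5039.
\item Dario, P., Harel, M. and Peled, R. (2024). Quantitative disorder effects in low-dimensional spin systems. \emph{Comm. Math. Phys.} \textbf{405}.
\item E, W., Khanin, K., Mazel, A. and Sinai, Ya. (2000). Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} \textbf{151} 877--960.
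\item Fogler, M. M. (2002). Low-frequency dynamics of disordered XY spin chains and pinned density waves: from localized spin waves to soliton tunneling. \emph{Phys. Rev. Lett.} \textbf{88} 186402.
\item Gamarnik, D., Goldberg, D. A. and Weber, T. (2014). Correlation decay in random decision networks. \emph{Math. Oper. Res.} \textbf{39} 229--261.
\item Gurarie, V. and Chalker, J. T. (2003). Bosonic excitations in random media. \emph{Phys. Rev. B} \textbf{68} 134207.
\item Il'in, M. A., Karpov, V. G. and Parshin, D. A. (1987). Parameters of soft atomic potentials in glasses. \emph{Sov. Phys. JETP} \textbf{65} 165.
\item Iturriaga, R., Khanin, K. and Zhang, K. (2017). Exponential convergence of solutions for random Hamilton--Jacobi equations. arXiv:1703.10218.
\item Khanin, K. and Zhang, K. (2017). Hyperbolicity of minimizers and regularity of viscosity solutions for a random Hamilton--Jacobi equation. \emph{Comm. Math. Phys.} \textbf{355} 803--837.
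\item Kunz, H. and Souillard, B. (1980). Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires. \emph{Comm. Math. Phys.} \textbf{78} 201--246.
\item Lerner, E., D\"uring, G. and Bouchbinder, E. (2016). Statistics and properties of low-frequency vibrational modes in structural glasses. \emph{Phys. Rev. Lett.} \textbf{117} 035501.
\item Qu, Y., Blanchet, J. and Glynn, P. (2023). Computable bounds on convergence of Markov chains in Wasserstein distance via contractive drift. arXiv preprint.
\item Simon, B. and Spencer, T. (1989). Trace class perturbations and the absence of absolutely continuous spectra. \emph{Comm. Math. Phys.} \textbf{125} 113--125.
\item Stoner, E. C. and Wohlfarth, E. P. (1948). A mechanism of magnetic hysteresis in heterogeneous alloys. \emph{Philos. Trans. Roy. Soc. London Ser. A} \textbf{240} 599--642.
\item Wegner, F. (1981). Bounds on the density of states in disordered systems. \emph{Z. Phys. B} \textbf{44} 9--15.
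\item Weitz, D. (2006). Counting independent sets up to the tree threshold. In \emph{Proc. 38th ACM Symposium on Theory of Computing} 140--149.
\end{list}}

\end{document}
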